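\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\Zd}{\mathbb{Z}}
\newcommand{\Qd}{\mathbb{Q}}
\newcommand{\Rd}{\mathbb{R}}
\newcommand{\Cd}{\mathbb{C}}
\newcommand{\Pd}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Zh}{\widehat{\Zd}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\zv}{\mathbf{z}}
\newcommand{\Um}{\mathscr{U}}
\newcommand{\dd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Manin--Peyre conjecture for stably irrational hypersurfaces]
{The Manin--Peyre conjecture\\for some stably irrational Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

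\begin{abstract}
The Manin--Peyre conjecture is proved for explicit smooth Fano hypersurfaces
over $\Qd$ that are not stably rational over $\Cd$. The smallest is a sextic
in $\Pd^{19}$. They belong to a family of smooth hypersurfaces of degree $d$
for which the conjecture holds as soon as there are $3d+1$ variables. For a
second family, $2d+4$ variables suffice for the Hasse principle, weak
approximation and the lower bound with Peyre's constant. This is within three
variables of the square-root barrier.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth Fano variety over $\Qd$, and let $H$ be the height
attached to an adelic metric on its anticanonical bundle. The conjecture of
Manin \cite{FMT} and Peyre \cite{Pey} predicts that
\[
 \#\{x\in U : H(x)\le B\}=(c_H+o(1))\,B(\log B)^{\operatorname{rk}\operatorname{Pic}X-1}
\]
for an explicit constant $c_H$, where $U$ is obtained from $X(\Qd)$ by
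removing a suitable closed or thin subset. Blomer, Br\"udern, Derenthal and
Gagliardi \cite{BBDG1,BBDG2} established this for smooth spherical Fano
threefolds. Like toric varieties, flag varieties and group compactifications,
these threefolds are geometrically rational.

The conjecture makes no reference to rationality, and most Fano varieties are
expected to be irrational. Yet we know of no smooth Fano variety in the
literature that has been proved both to satisfy the conjecture and to be
irrational over $\Cd$. The natural candidates are smooth hypersurfaces of
degree $d$ in $n$ variables, but the general results on the two questions
cover different ranges. Schreieder \cite{Sch} proves that very general ones
are stably irrational for $n$ up to about $2^{d-2}$. Birch's asymptotic
formula \cite{Bir} needs $n>(d-1)2^d$; see \cite{BP,DW} for refinements and
\cite{HL} for function fields.

In this paper we construct hypersurfaces that have both properties. There are
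two ingredients.

\medskip

The first is suggested by the torsor equations in \cite{BBDG1,BBDG2}, which
are accessible because they contain a bilinear term. A variable that occurs
only linearly makes a variety rational, and it cannot occur in a nonsingular
form of degree $d\ge3$. Bilinear estimates, however, tolerate arbitrary
weights on the individual variables. We may therefore add terms of degree $d$
in each variable separately, and these terms supply both smoothness and
irrationality. We arrange the bilinear terms along a path
$y_1y_2,y_2y_3,\dots$. The exponential sum then becomes a product of
matrices, and every edge of the path yields square-root cancellation.

The second concerns the coefficients of the edges. A bilinear term has degree
two, whereas we must detect an equation of degree $d$. We multiply the edges
by monomials that behave like the place values of a number system. The
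resulting mean value can be estimated one digit at a time, with nothing more
than the divisor bound.

\medskip

To state the results, let $d\ge3$ and $h=d-2$. We work with
$n=m+2d+2$ variables
\[
 \zv=(\xv,\yv),\qquad \xv=(x_0,\dots,x_{m-1}),\qquad \yv=(y_0,\dots,y_{2d+1}).
\]
Choose monomials $M_0,\dots,M_h$ from one row of Table~\ref{tab}, and put
\[
 (c_1,\dots,c_d)=(c_{d+1},\dots,c_{2d})=(M_0,M_1,\dots,M_h,M_h).
\]

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\hline
type & $M_j$ & range of $m$ & range of $n$\\
\hline\hline
$A$ & $x_0^{h-j}x_1x_2\cdots x_j$ & $m\ge d-1$ & $n\ge 3d+1$\\
$B$ & $x_0^{h-j}x_1^{j}$ & $m\ge 2$ & $n\ge 2d+4$\\
\hline
\end{tabular}
\caption{The two types of chain forms}\label{tab}
\end{table}

A \emph{chain form} of the chosen type is a form
\begin{equation}\label{eq:F}
 F(\zv)=\sum_{i=0}^{2d+1}f_i(\xv,y_i)+\sum_{k=1}^{2d}a_k\,c_k(\xv)\,y_ky_{k+1}.
\end{equation}
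Here the $a_k$ are nonzero integers, and the $f_i$ are arbitrary integral
forms of degree $d$ with $f_i(\mathbf 0,1)\ne0$. Note that $y_0$ does not lie
on the path. Nonsingular chain forms exist for all $n$ in the table: it
suffices that $F$ reduce to the Fermat form modulo a prime not dividing $d$.

For a smooth hypersurface $X=\{F=0\}\subset\Pd^{n-1}$, let $\tau_H$ be
Peyre's Tamagawa measure on $X(\Ad)$. The Picard rank is one, and Peyre's
constant is $c_H=\tau_H(X(\Ad))/(n-d)$. For an open subvariety $U\subset X$
and $W\subset X(\Ad)$, write
\[
 N_{U,W}(B)=\#\{x\in U(\Qd)\cap W: H(x)\le B\}.
\]

\begin{theorem}\label{thm:irr}
Let $\nu\ge4$ and $n=2^\nu+\nu$, and let $d$ be an even integer with
$\nu+2\le d\le (n-1)/3$. There is a smooth Fano hypersurface
$X\subset\Pd^{n-1}_\Qd$ of degree $d$ such that $X_\Cd$ is not stably
rational and the Manin--Peyre conjecture holds for $X$. More precisely, there
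is a dense open $U\subset X$ such that
\[
 \#\{x\in U(\Qd):H(x)\le B\}=(1+o(1))\,c_HB,\qquad c_H>0,
\]
for every anticanonical height $H$.
\end{theorem}

The equation of $X$ is \eqref{eq:example} below. The case $\nu=4$ is a sextic
in $\Pd^{19}$, whereas Birch's theorem for sextics needs $321$ variables. The
irrationality comes from Schreieder's work. The counting is a special case of
the following result.

\begin{theorem}\label{thm:A}
Let $X$ be defined by a nonsingular chain form of type $A$, and let
$U=\{x_0x_1\cdots x_h\ne0\}\subset X$. For every anticanonical height $H$ and
every Borel set $W\subset X(\Ad)$ with $\tau_H(\partial W)=0$, we have
\[
 \lim_{B\to\infty}\frac{N_{U,W}(B)}{B}=\frac{\tau_H(W)}{n-d}.
\]
\end{theorem}

Square-root cancellation in every variable would make the circle method work
for $n\ge 2d+1$. Forms of type $B$ come close to this barrier.

\begin{theorem}\label{thm:B}
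Let $X$ be defined by a nonsingular chain form of type $B$. For every
anticanonical height $H$, every dense open $U\subset X$ and every open
$W\subset X(\Ad)$, we have
\[
 \liminf_{B\to\infty}\frac{N_{U,W}(B)}{B}\ge\frac{\tau_H(W)}{n-d}.
\]
In particular, $X$ satisfies the Hasse principle and weak approximation.
\end{theorem}

For comparison, diagonal forms of large degree currently need about $d^2$
variables for the asymptotic formula \cite{BDG,Woo}, and Waring's problem
needs about $d\log d$ variables for solubility \cite{BW}. Birch, Davenport and
Lewis \cite{BDL} reached $2d+1$ variables with sums of norm forms, also by
means of the divisor bound, but their hypersurfaces are singular for $d\ge3$.
The use of bilinear terms to remove arbitrary weights goes back to
Vinogradov. Our use of it is related to work on quadratic forms in primes
\cite{Liu,Zhao}.

These results have clear limits. They concern special hypersurfaces, and say
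nothing about general ones or about irrational Fano threefolds. In
Theorem~\ref{thm:B} we do not obtain the matching upper bound for $d\ge4$,
because we cannot control the points at which $(x_0:x_1)$ has small height.

\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, and $|\cdot|$ is the maximum norm. Implied
constants may depend on $F$, on $\varepsilon>0$ and on the fixed test
functions.

\part{Analysis of the chain equation}

\section{A counting lemma}

The following estimate plays the role of Hua's lemma.

\begin{lemma}\label{lem:count}
Fix nonzero integers $b_1,\dots,b_d$ and $C\ge1$. For $T\ge1$, let
$\mathscr X$ be the set of $\xv\in\Zd^m$ with $|\xv|\le T$ and
$M_0(\xv)M_h(\xv)\neq0$. In type $B$, require in addition that
$|x_1|\ge T/C$ and $\gcd(x_0,x_1)\le C$. Then the equation
\begin{equation}\label{eq:aux}
 \sum_{k=1}^d b_k\,c_k(\xv)\,u_kv_k=0
\end{equation}
has $O(T^{m+d+\varepsilon})$ solutions with $\xv\in\mathscr X$ and integers
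$|u_k|,|v_k|\le T$.
\end{lemma}

\begin{proof}
For given $r$, the equation $uv=r$ has $O(T)$ solutions with $|u|,|v|\le T$,
and only $O(T^\varepsilon)$ if $r\ne0$. Hence
\begin{equation}\label{eq:last}
 b_{d-1}u_{d-1}v_{d-1}+b_du_dv_d=r
\end{equation}
has $O(T^{2+\varepsilon})$ solutions, uniformly in $r$.

Put $s_j=b_{j+1}u_{j+1}v_{j+1}$ for $0\le j<h$, and let $s_h$ be the left
side of \eqref{eq:last}. For $1\le j\le h$, put $\xi_j=x_j$ in type $A$ and
$\xi_j=x_1$ in type $B$. Then $M_j=x_0^{h-j}\xi_1\cdots\xi_j$, all of
$x_0,\xi_1,\dots,\xi_h$ are nonzero, and \eqref{eq:aux} reads
$\sum_{j=0}^hs_jM_j=0$. Define the carries
\[
 r_j=\frac{1}{\xi_1\cdots\xi_j}\sum_{i\le j}s_iM_i .
\]
They satisfy
\begin{equation}\label{eq:carry}
 r_0=s_0x_0^h,\qquad r_j=\frac{r_{j-1}}{\xi_j}+s_jx_0^{h-j}\quad(1\le j\le h).
\end{equation}
Since $\xi_1\cdots\xi_{j+1}$ divides $M_i$ for $i>j$, every solution has
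\[
 r_j\in\xi_{j+1}\Zd\quad(0\le j<h),\qquad r_h=0 .
\]
Moreover $r_j\ll T^d$.

\emph{Type $A$.} First choose $x_0$ and $x_{h+1},\dots,x_{m-1}$, in
$O(T^{m-h})$ ways. Then, for $j=0,\dots,h-1$ in turn, choose the triple
$(u_{j+1},v_{j+1},x_{j+1})$. By \eqref{eq:carry}, the carry $r_j$ depends
only on earlier choices and on $u_{j+1}v_{j+1}$.
\begin{itemize}
\item If $r_j\ne0$, there are $O(T^2)$ pairs $(u_{j+1},v_{j+1})$. Each leaves
$O(T^\varepsilon)$ values for the divisor $x_{j+1}$ of $r_j$.
\item If $r_j=0$, then $u_{j+1}v_{j+1}$ is determined because $x_0\ne0$. This
leaves $O(T)$ pairs and $O(T)$ values of $x_{j+1}$.
\end{itemize}
So each step has $O(T^{2+\varepsilon})$ choices. Finally, $r_h=0$ is an
equation of the shape \eqref{eq:last}. The total is
$O(T^{m-h+2h+2+\varepsilon})=O(T^{m+d+\varepsilon})$.

\emph{Type $B$.} First choose $\xv$, in $O(T^m)$ ways. For $j=0,\dots,h-1$ in
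turn, the condition $x_1\mid r_j$ fixes
$b_{j+1}x_0^{h-j}u_{j+1}v_{j+1}$ modulo $x_1$. We have
$\gcd(b_{j+1}x_0^{h-j},x_1)\ll1$ and $|x_1|\gg T$. Hence $u_{j+1}v_{j+1}$
takes $O(T)$ values, and there are $O(T^{1+\varepsilon})$ pairs
$(u_{j+1},v_{j+1})$. Together with \eqref{eq:last}, this gives
$O(T^{m+h+2+\varepsilon})$ solutions, as required.
\end{proof}

\section{Exponential sums}

\subsection{Sums along a path}
For a positive integer $Q$, put
\begin{equation}\label{eq:g}
 \Phi(\gamma)=\sum_{|v|\le 2Q}\Bigl(1-\frac{|v|}{2Q}\Bigr)e(\gamma v),\qquad
 g(\beta)=\sum_{|u|\le2Q}\Phi(\beta u).
\end{equation}
Both functions are nonnegative, since $\Phi$ is a Fej\'er kernel.

\begin{lemma}\label{lem:path}
Let $t\ge1$ and $\beta_1,\dots,\beta_t\in\Rd$, and let
$\psi_1,\dots,\psi_{t+1}\colon\Zd\to\Cd$ be bounded by $1$ in absolute value.
Then
\[
 \Bigl|\sum_{|y_1|,\dots,|y_{t+1}|\le Q}\ \prod_{i=1}^{t+1}\psi_i(y_i)\;
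 e\Bigl(\sum_{k=1}^t\beta_ky_ky_{k+1}\Bigr)\Bigr|
 \le(2Q+1)\prod_{k=1}^t\bigl(2g(\beta_k)\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $K_\beta$ be the matrix $(e(\beta yy'))_{|y|,|y'|\le Q}$. For every
vector $\lambda$ we have
\begin{align*}
 \|K_\beta\lambda\|_2^2
 &\le2\sum_{|y|\le2Q}\Bigl(1-\frac{|y|}{2Q}\Bigr)
   \Bigl|\sum_{y'}\lambda_{y'}e(\beta yy')\Bigr|^2\\
 &=2\sum_{y',y''}\lambda_{y'}\overline{\lambda_{y''}}\,\Phi(\beta(y'-y''))
 \le2g(\beta)\|\lambda\|_2^2 .
\end{align*}
The sum in the lemma equals
$\psi_1^{\top}K_{\beta_1}D_2K_{\beta_2}\cdots D_tK_{\beta_t}\psi_{t+1}$, where
$D_i$ is the diagonal matrix with entries $\psi_i(y)$. Each $D_i$ has
operator norm at most $1$, and the two outer vectors have norm at most
$(2Q+1)^{1/2}$.
\end{proof}

\subsection{Local sums and integrals}\label{sec:local}
From now on $F$ is a nonsingular chain form, so $n\ge2d+4$. For a place $v$,
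let $\omega_v$ be the Leray measure $\mathrm d\zv/\mathrm dF$ on
$\{\zv\in\Qd_v^n\setminus\{\mathbf 0\}:F(\zv)=0\}$.

We use the following \emph{test functions}. Let
$w(\zv)=\prod_iw_i(z_i)$ with $w_i\in C_c^\infty(\Rd)$. Fix a positive integer
$L$ and $\zv^*\in\Zd^n$, and define $\varphi=\prod_p\varphi_p$ on $\Zh^n$ as
follows. For $p\mid L$, let $\varphi_p$ be the characteristic function of the
class $\zv\equiv\zv^*\bmod p^{v_p(L)}$. For $p\nmid L$, let
\[
 \varphi_p=1\quad\text{in type $A$},\qquad
 \varphi_p=\mathbf 1_{(x_0,x_1)\not\equiv(0,0)\bmod p}\quad\text{in type $B$}.
\]
In type $B$ we assume moreover that
\begin{equation}\label{eq:adm}
 x_1\ne0\text{ on }\operatorname{supp}w,\qquad
 (x_0^*,x_1^*)\not\equiv(0,0)\bmod p^{v_p(L)}\ \text{ for all }p\mid L .
\end{equation}
Then $\gcd(x_0,x_1)\mid L$ for every $\zv\in\Zd^n$ with $\varphi(\zv)\ne0$.
Put
\[
 A(a/q)=\int_{\Zh^n}\varphi(\zv)\,e\Bigl(\frac{aF(\zv)}q\Bigr)\dd\zv,\qquad
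 I(\beta)=\int_{\Rd^n}w(\zv)\,e(\beta F(\zv))\dd\zv .
\]

\begin{lemma}\label{lem:local}
We have
\[
 \sum_{q\ge1}q^{1/2}\sideset{}{^*}\sum_{a\bmod q}|A(a/q)|<\infty,\qquad
 I(\beta)\ll(1+|\beta|)^{-n/d},
\]
and
\[
 \sum_{q\ge1}\sideset{}{^*}\sum_{a\bmod q}A(a/q)=\prod_p\omega_p(\varphi_p),
 \qquad\int_\Rd I(\beta)\dd\beta=\omega_\infty(w).
\]
Both $\omega_p(\varphi_p)$ and $\omega_p(\Zd_p^n)$ are $1+O(p^{-2})$.
\end{lemma}

\begin{proof}
The integral $A(a/q)$ is a product of local integrals
$A_p(b/p^k)=\int_{\Zd_p^n}\varphi_p\,e(bF/p^k)$. Let $k\ge1$ and $p\nmid b$.
Call $p$ good if $p\nmid dL\prod_if_i(\mathbf0,1)$ and $F$ is nonsingular
modulo $p$.

On primitive vectors of $\Zd_p^n$, the gradient $\nabla F$ has valuation at
most some $\gamma_p$, and $\gamma_p=0$ for good $p$. Split the primitive
vectors into classes modulo $p^{\ell-1-\gamma_p}$. For $\ell\ge2\gamma_p+2$,
Taylor's formula shows that $e(bF/p^\ell)$ has mean zero on each class. By
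homogeneity, the vectors of valuation $j$ therefore contribute nothing to
$A_p(b/p^k)$ if $k-jd>\kappa_p$. Here $\kappa_p$ is a constant, and we may
take $\kappa_p=1$ for good $p$. Thus
\begin{equation}\label{eq:pk}
 |A_p(b/p^k)|\le p^{-n\lceil(k-\kappa_p)/d\rceil}.
\end{equation}

Now let $p$ be good and $k=1$. If $\varphi_p=1$, Deligne's bound
\cite[Th\'eor\`eme 8.4]{Del} gives $A_p(b/p)\ll p^{-n/2}\le p^{-5}$. In type
$B$ we must subtract the contribution of $x_0\equiv x_1\equiv0$. There all
$c_k$ vanish modulo $p$, so the sum over $\yv$ factors. Weil's bound in each
of the $2d+2$ variables $y_i$ shows that this contribution is
$O(p^{-2-(d+1)})$.

For $k\ge2$, put $j=\lceil(k-1)/d\rceil\ge1$. Then $k\le(d+1)j$, and hence
$\frac32k-nj\le-2j$. It follows that
\[
 \sum_{k\ge1}p^{3k/2}\max_{p\nmid b}|A_p(b/p^k)|\ll p^{-2}
\]
for good $p$. By \eqref{eq:pk}, the series also converges for the finitely
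many other primes. This proves the first assertion. The local factor of the
singular series is, as usual,
\[
 \lim_{k\to\infty}p^k\int_{\Zd_p^n}\varphi_p\,\mathbf 1_{p^k\mid F}\dd\zv=\omega_p(\varphi_p).
\]
The same estimates apply with $1$ in place of $\varphi_p$, and they give the
last assertion.

For $|\beta|\ge1$, the region $|\zv|\ll|\beta|^{-1/d}$ contributes
$O(|\beta|^{-n/d})$ to $I(\beta)$. Since $\nabla F\ne0$ away from the origin,
repeated integration by parts bounds a smooth dyadic piece $|\zv|\asymp r$ by
$O(r^n(|\beta|r^d)^{-n})$. Summing over $r\gg|\beta|^{-1/d}$ gives the bound
for $I$. Its integral is $\omega_\infty(w)$ by Fourier inversion.
\end{proof}

\section{The asymptotic formula}

Let $\Um=\{\zv\in\Zd^n:M_0(\xv)M_h(\xv)\ne0\}$.

\begin{prop}\label{prop:asymp}
There is $\delta>0$, depending only on $d$, such that for all test functions
$w,\varphi$ and $P\ge1$ we have
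\[
 \sum_{\substack{\zv\in\Um\\F(\zv)=0}}w(\zv/P)\varphi(\zv)
 =\omega_\infty(w)\prod_p\omega_p(\varphi_p)\,P^{n-d}+O(P^{n-d-\delta}).
\]
\end{prop}

The proof occupies this section. We may assume that $P$ is large and that
$|w_i|\le1$. The left side is $\int_0^1S(\alpha)\dd\alpha$, where
\[
 S(\alpha)=\sum_{\zv\in\Um}w(\zv/P)\varphi(\zv)\,e(\alpha F(\zv)).
\]
Put $\Delta=1/14$. Let $\mathfrak M\subset\Rd/\Zd$ be the union of the
disjoint arcs $|\alpha-a/q|\le P^{\Delta-d}$ with $q\le P^\Delta$ and
$\gcd(a,q)=1$, and let $\mathfrak m$ be its complement.

\subsection{The minor arcs}
Fix $\xv$. The weight and the congruence conditions factor over the variables
$y_i$. By \eqref{eq:F}, the sum over $\yv$ is therefore a product
$S_0(\alpha,\xv)S_1(\alpha,\xv)$, where $S_0$ is the sum over $y_0$ and $S_1$
is the sum over $y_1,\dots,y_{2d+1}$.

In $S_0$ we write $y_0=y_0^*+Lt$. The phase is then a polynomial of degree
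$d$ in $t$ with leading coefficient $\lambda\alpha$, where
$\lambda=f_0(\mathbf0,1)L^d$ is a fixed nonzero integer. Dirichlet's theorem
provides a reduced fraction $b/r$ with $r\le P^{d-\Delta/2}$ and
$|r\lambda\alpha-b|\le P^{\Delta/2-d}$. If $\alpha\in\mathfrak m$, then
$r>P^{\Delta/2}$. Weyl's inequality \cite[Lemma 2.4]{Vau} is uniform in the
lower coefficients. Together with partial summation it gives
\begin{equation}\label{eq:weyl}
 S_0(\alpha,\xv)\ll P^{1-\Delta2^{-d}+\varepsilon}\qquad(\alpha\in\mathfrak m),
\end{equation}
uniformly in $\xv$.

Choose an integer $Q\asymp P$ such that $w(\zv/P)=0$ for $|\zv|>Q$. We apply
Lemma~\ref{lem:path} to $S_1$, absorbing $e(\alpha f_i(\xv,y_i))$ into
$\psi_i$. With $g_k=g(\alpha a_kc_k(\xv))$, we obtain
\[
 S_1(\alpha,\xv)\ll P\prod_{k=1}^{2d}g_k^{1/2}
 \le P\Bigl(\prod_{k=1}^{d}g_k+\prod_{k=d+1}^{2d}g_k\Bigr).
\]
By \eqref{eq:g} and orthogonality, the integral of either product over
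$\alpha\in\Rd/\Zd$ is at most the number of solutions of an equation
\eqref{eq:aux} with $|u_k|,|v_k|\le2Q$. The relevant $\xv$ lie in the set
$\mathscr X$ of Lemma~\ref{lem:count} with $T=2Q$; in type $B$ this follows
from \eqref{eq:adm}. Hence
\[
 \sum_{\xv}\int_0^1|S_1(\alpha,\xv)|\dd\alpha\ll P^{m+d+1+\varepsilon}=P^{n-d-1+\varepsilon}.
\]
Combining this with \eqref{eq:weyl}, we conclude that
\begin{equation}\label{eq:minor}
 \int_{\mathfrak m}|S(\alpha)|\dd\alpha\ll P^{n-d-\Delta2^{-d}+\varepsilon}.
\end{equation}

\subsection{The major arcs}
Let $\alpha=a/q+\beta\in\mathfrak M$. We claim that
\begin{equation}\label{eq:major}
 S(\alpha)=P^nA(a/q)I(\beta P^d)+O(P^{n-4\Delta}).
\end{equation}
In type $B$ we have
\[
 \varphi(\zv)=\mathbf 1_{\zv\equiv\zv^*\bmod L}
 \sum_{\substack{k\mid x_0,\ k\mid x_1\\\gcd(k,L)=1}}\mu(k)
\]
on $\Um$ and almost everywhere on $\Zh^n$. In type $A$ only the term $k=1$ is
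present. Put $K=P^{4\Delta}$. Since $x_0x_1\ne0$ on $\Um$, the terms $k>K$
contribute $O(P^n/K)$ to $S(\alpha)$. They contribute $O(1/K)$ to $A(a/q)$.
In the other terms we drop the condition $\zv\in\Um$, at the cost of
$O(KP^{n-1})$.

For each $k\le K$, split $\zv$ into classes modulo $qLk\le P$. The function
$w(\zv/P)e(\beta F(\zv))$ has gradient $O(P^{\Delta-1})$. Replacing its sums
over these classes by integrals therefore costs $O(P^n\cdot qkP^{\Delta-1})$.
The total error is
\[
 O\bigl(P^n(K^{-1}+K^2P^{2\Delta-1})\bigr)=O(P^{n-4\Delta}),
\]
which proves \eqref{eq:major}.

The measure of $\mathfrak M$ is $O(P^{3\Delta-d})$, so
\[
 \int_{\mathfrak M}S(\alpha)\dd\alpha
 =P^{n-d}\sum_{q\le P^\Delta}\sideset{}{^*}\sum_{a\bmod q}A(a/q)
 \int_{|\beta|\le P^\Delta}I(\beta)\dd\beta+O(P^{n-d-\Delta}).
\]
By Lemma~\ref{lem:local}, completing the sum and the integral costs
$O(P^{n-d-\Delta/2})$. Together with \eqref{eq:minor}, this proves
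Proposition~\ref{prop:asymp}.

\part{Proofs of the theorems}

\section{Heights and Peyre's constant}

By Lemma~\ref{lem:local}, the product $\omega=\omega_\infty\prod_p\omega_p$
is a Radon measure on $\Rd^n\times\Zh^n$. Let $\omega^*$ be its restriction
to the vectors that are primitive at every prime.

An anticanonical height is given on primitive integral zeros of $F$ by
$H(\zv)=\eta(\zv,\zv)$. Here $\eta(\zv_\infty,\zv_f)$ is a positive
continuous function of a nonzero real zero $\zv_\infty$ and a primitive zero
$\zv_f\in\Zh^n$. It satisfies
\[
 \eta(t\zv_\infty,u\zv_f)=|t|^{n-d}\eta(\zv_\infty,\zv_f)\qquad
 (t\in\Rd^\times,\ u\in\Zh^\times).
\]
For $W\subset X(\Ad)$, let $\widetilde W$ be the bounded set of
$(\zv_\infty,\zv_f)$ above $W$ with $\eta\le1$. The standard description of
the Tamagawa measure of a hypersurface \cite[\S5]{Pey} gives
\begin{equation}\label{eq:peyre}
 \tfrac12\,\omega^*(\widetilde W)=\frac{\tau_H(W)}{n-d}.
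\end{equation}
Indeed, integration along the lines of the cone produces the factor
$2/(n-d)$ at the real place and the convergence factor $1-1/p$ at $p$. By
homogeneity, the set $\eta=1$ is null. Finally, put
\[
 \mu_P=P^{d-n}\sum_{\zv\in\Um,\ F(\zv)=0}\delta_{(\zv/P,\zv)},
\]
and let $\mu_P^*$ be the part coming from primitive $\zv$. For
$U=\{M_0M_h\ne0\}$ and $B=P^{n-d}$, we have
\begin{equation}\label{eq:N}
 N_{U,W}(B)/B=\tfrac12\,\mu_P^*(\widetilde W).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}}
In type $A$, every $\Psi\in C_c(\Rd^n\times\Zh^n)$ is a uniform limit of
linear combinations of test functions with supports in a fixed compact set.
So Proposition~\ref{prop:asymp} gives $\mu_P(\Psi)\to\omega(\Psi)$.

The proposition also shows that $\Um$ contains $O(T^{n-d})$ zeros of $F$ with
$|\zv|\le T$, for all $T>0$. Hence
$\mu_P(|\Psi|\mathbf 1_{k\mid\zv})\ll k^{d-n}$, uniformly in $P$ and $k$. By
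M\"obius inversion and dominated convergence,
\[
 \mu_P^*(\Psi)=\sum_{k\ge1}\mu(k)\,\mu_P(\Psi\mathbf 1_{k\mid\zv})
 \longrightarrow\sum_{k\ge1}\mu(k)\,\omega(\Psi\mathbf 1_{k\mid\zv})=\omega^*(\Psi).
\]
All these measures live on the closed set of zeros of $F$ with $\zv_f$
primitive. In that set, $\widetilde W$ has $\omega^*$-null boundary. The
theorem now follows from \eqref{eq:peyre} and \eqref{eq:N}.

\subsection{Proof of Theorem~\ref{thm:B}}
Let $w\ge0$ be as in Section~\ref{sec:local}, with $x_1\ne0$ on its support.
Let $\mathscr C\subset\Zh^n$ be a residue class modulo $L_0$, and let $L$ be
a multiple of $L_0$. Consider the classes $\zv^*$ modulo $L$ in $\mathscr C$
that satisfy \eqref{eq:adm} and are primitive at every $p\mid L$. The
corresponding functions $\varphi$ add up to the characteristic function of a
set $E_L\subset\mathscr C$ of primitive vectors. By
Proposition~\ref{prop:asymp},
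\[
 \liminf_{P\to\infty}\mu_P^*(w\otimes\mathbf 1_{\mathscr C})\ge\omega^*(w\otimes\mathbf 1_{E_L}).
\]

A primitive vector in $\mathscr C\setminus E_L$ satisfies
$x_0\equiv x_1\equiv0\bmod p^{\max(1,v_p(L))}$ for some $p$. By the last
assertion of Lemma~\ref{lem:local}, this condition has $\omega_p$-measure
$O(p^{-2})$, uniformly in $L$. For fixed $p$, its measure tends to zero as
$v_p(L)\to\infty$, because a proper subvariety of the cone is null. Taking
$L=L_0\,\ell!$ with $\ell\to\infty$, we obtain
\[
 \liminf_{P\to\infty}\mu_P^*(w\otimes\mathbf 1_{\mathscr C})\ge\omega^*(w\otimes\mathbf 1_{\mathscr C}).
\]
Every hyperplane is $\omega_\infty$-null. So, up to a null set, any open
$O\subset\Rd^n\times\Zh^n$ is a countable disjoint union of products of a
residue class and an open box on which $x_1\ne0$. It follows that
$\liminf\mu_P^*(O)\ge\omega^*(O)$.

Apply this to the part of $\widetilde W$ where $\eta<1$ and where the real
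component lies above the given open subvariety $U$. This part is relatively
open and has the same measure as $\widetilde W$. Then \eqref{eq:peyre} gives
the lower bound. Since $\tau_H(W)>0$ for every nonempty open $W$, the set
$X(\Qd)$ is dense in $X(\Ad)$.

\section{The irrational examples}

\subsection{Schreieder's degeneration}
Let $\nu\ge4$, and let $d\ge\nu+2$ be even. Let $m_1,\dots,m_{2^\nu-1}$ be
the monomials
\[
 x_0^{d-2-\epsilon_1-\dots-\epsilon_\nu}x_1^{\epsilon_1}\cdots x_\nu^{\epsilon_\nu},
 \qquad\epsilon\in\{0,1\}^\nu\setminus\{\mathbf0\},
\]
in any order. In $n=2^\nu+\nu$ variables, put
\[
 Z=\Bigl(\sum_{j=0}^\nu x_j^{d/2}\Bigr)^2-x_0^{d-\nu}x_1\cdots x_\nu
 +\sum_{i=1}^{2^\nu-1}m_i\,t_i^2 .
\]

\begin{theorem}[Schreieder]\label{thm:sch}
Let $p$ be an odd prime. If a smooth hypersurface $X\subset\Pd^{n-1}_\Qd$
reduces modulo $p$ to $\{Z=0\}$, then $X_\Cd$ is not stably rational.
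\end{theorem}

The form $Z$ defines the special fibre of the examples over $\Qd$ in
\cite[\S1.2]{Sch}, where $t=1$ and the dimension is $2^\nu+\nu-2$. Schreieder
proves these examples stably irrational by showing that $\{Z=0\}$ over
$\overline{\mathbb F}_p$ satisfies the hypothesis of
\cite[Proposition 3.1]{Sch}. Namely, it carries a nonzero unramified
cohomology class that vanishes above the singular locus on an alteration of
odd degree; see \cite[\S1.5, Theorem 1.3 and Appendix A]{Sch}. That
hypothesis involves only the special fibre, so the conclusion holds for every
smooth lift.

\subsection{Proof of Theorem~\ref{thm:irr}}
Put $m=n-2d-2$. Our assumptions give $m\ge d-1\ge\nu+1$. We may therefore
rename $t_1,\dots,t_{2d+2}$ as $y_0,\dots,y_{2d+1}$, and the remaining $t_i$
as $x_{\nu+1},\dots,x_{m-1}$. Choose distinct odd primes $p,q$ not dividing
$d$. With the monomials $c_k$ of type $A$, let $X$ be defined by
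\begin{equation}\label{eq:example}
 F=qZ+p\Bigl(\sum_{j=0}^{m-1}x_j^d-y_0^d+\sum_{i=1}^{2d+1}y_i^d\Bigr)
 +pq\sum_{k=1}^{2d}c_k(\xv)\,y_ky_{k+1}.
\end{equation}
For the sextic in $\Pd^{19}$ one can take $p=5$ and $q=7$.

Modulo $q$, the form $F$ is diagonal and nonsingular, so $X$ is smooth. It is
Fano because $d<n$. Modulo $p$, the form $F$ is a unit multiple of $Z$. By
Theorem~\ref{thm:sch}, $X_\Cd$ is not stably rational.

Every monomial of $Z$ involves at most one of the $y_i$ and vanishes at
$\xv=\mathbf0$. Hence $F$ is a chain form of type $A$ with
$f_i(\mathbf0,1)=\pm p$ and $a_k=pq$. Theorem~\ref{thm:A} with $W=X(\Ad)$
gives the asymptotic formula. Finally, the point with $y_0=y_1=1$ and all
other coordinates zero lies on $X$. So $X(\Ad)\ne\emptyset$, and $c_H>0$.
This completes the proof.

\begin{remark}
In much larger dimension, Vinogradov's mean value theorem can replace the
path. Let $F=\sum_{i=0}^{s-1}f_i(\xv,y_i)$ be nonsingular, with
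$f_i(\mathbf0,1)\ne0$ and $s>d(d+1)$. Fix $\xv$, and consider the $d(d+1)$-th
moment over $\alpha$ of the sum over $y_i$. In the underlying equation, the
differences of the first $d-1$ power sums take $O(P^{d(d-1)/2})$ values and
determine the difference of the $d$-th power sums. By \cite{BDG}, the moment
is therefore $O(P^{d^2+\varepsilon})$, uniformly in $\xv$. H\"older's
inequality and \eqref{eq:weyl} now give \eqref{eq:minor}, and the major arcs
are unchanged. This more classical argument gives the asymptotic formula for
Schreieder's unmodified equations with $\nu=7$ and $d=10$, which have $135$
variables.
\end{remark}

\end{document}
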